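\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\F}{\mathcal F}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\hf}{\tfrac12}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}

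\begin{document}

\title[Characters of real general linear Lie supergroups]{Irreducible characters of real general linear Lie supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the characters of all irreducible Harish-Chandra modules over the real Lie supergroups $GL(m|n,\R)$, $GL(m|n,\HH)$ and $U(m_1,m_2|n_1,n_2)$, with no restriction on the infinitesimal character or the degree of atypicality. They are given by the dual canonical basis of a tensor product of two quantum group modules, built from the Lusztig-Vogan $W$-graphs of the two factors of the even subgroup. The same basis computes the Jantzen filtrations of the Kac modules.
\end{abstract}

\maketitle

\section{Introduction}

The irreducible characters attached to a reductive Lie algebra are known in three classical settings. Weyl's formula deals with finite-dimensional modules, the Kazhdan-Lusztig polynomials with highest weight modules, and the polynomials of Lusztig and Vogan \cite{LV,Vo} with admissible representations of real groups.

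For the general linear and ortho-symplectic Lie superalgebras the first two settings are well understood. Kac \cite{K} extended Weyl's formula to typical modules. The closed formula proposed by Kac and Wakimoto \cite{KW} for the larger class of tame modules was proved by Chmutov, Hoyt and Reif \cite{CHR} for $\gl(m|n)$, and by Cheng and Kwon \cite{CK} in the ortho-symplectic case (see also \cite{GK}). Algorithms for arbitrary finite-dimensional modules were given in \cite{Se,GS}. Brundan \cite{Br} discovered that the answer for $\gl(m|n)$ is the dual canonical basis of $\Lambda^m\V\otimes\Lambda^n\V^*$, where $\V$ is the natural module of a quantum group of type $A_\infty$. Canonical bases also govern category $\mc O$ \cite{CLW,BLW,BW} and categories of Whittaker modules \cite{CCM}.

Much less is known in the third setting. Admissible representations of a real reductive supergroup correspond to Harish-Chandra supermodules \cite{Al}, and the strongly typical ones reduce to the even subgroup \cite{Go}. For $\gl(m|n)$, the irreducible supermodules $L(\pi)$ are labeled by the irreducible modules $\pi$ of the even part \cite{CM}. We know of no character formula for general atypical $L(\pi)$. The tools used for category $\mc O$, such as odd reflections and the uniqueness of tensor product categorifications, rely on highest weight theory, which is not available here.

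In this paper we solve the problem for the real forms $GL(m|n,\R)$, $GL(m|n,\HH)$ and $U(m_1,m_2|n_1,n_2)$. The even subgroup is a product of two real general linear groups. We attach to its factors two quantum group modules $\mc M(K_1)$ and $\mc M(K_2)$, whose bases are their irreducible admissible representations and whose structure constants are read off from the Lusztig-Vogan $W$-graphs. Our main result (Theorem \ref{thm:main} and Corollary \ref{cor:char}) is that
\[
\ch L(\pi)=\ch\Lambda(\mf u^-)\sum_\tau \ell_{\pi\tau}(1)\,\ch\tau .
\]
Here $\mf u^-$ is the negative odd part of $\gl(m|n)$, and the $\ell_{\pi\tau}(q)$ are the coefficients of the dual canonical basis of $\mc M(K_1)\otimes\mc M(K_2)$, the second factor being twisted by a reflection of the Dynkin diagram. The inverse of the matrix $(\ell_{\pi\tau}(q))$ describes the Jantzen filtrations of the Kac modules. For compact even subgroup this is Brundan's theorem, together with the description of Jantzen layers in \cite{SZ}. We do not treat the ortho-symplectic real forms, nor the real form of $\gl(n|n)$ with even part $\gl(n,\C)$.

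The paper is organized as follows. Section \ref{sec:prelim} introduces the Kac modules and their purely even counterparts, the parabolic Verma modules over $\gl(m+n)$. We observe that their Jantzen filtrations are computed by one and the same rule from certain modules over degenerate affine Hecke algebras, except for a twist by the sign automorphism (Lemma \ref{lem:univ}).

In Section \ref{sec:LV} we construct $\mc M(K)$, state the identity to be proved, and prove its even counterpart by localization (Proposition \ref{prop:even}). This combines known ideas: the Jantzen conjecture \cite{BB2}, induction of $W$-graphs \cite{HY}, and quantum Schur duality \cite{FKK}.

The main new step is in Section \ref{sec:twist}. We show that, up to any given degree, the sign twist of an irreducible representation of a real general linear group is realized by an irreducible representation of another such group (Theorem \ref{thm:twist}). This operation exchanges real and quaternionic groups, and preserves the class of unitary groups. It takes the place of the conjugation of partitions in the super duality of \cite{CWZ,CL}. For unitary groups we use the Hecke algebra actions of \cite{EFM,CT}. For the others we interpolate in the rank, in the spirit of Deligne's categories and of \cite{Et}.

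The character formula is deduced in Section \ref{sec:proof}.

\vspace{.2cm}\noindent{\bf Notation.} Lie superalgebras and their modules are complex, and supermodules are considered up to parity change. A bar denotes the substitution $q\mapsto q^{-1}$, and $[k]=(q^k-q^{-k})/(q-q^{-1})$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Harish-Chandra modules over $\gl(n)$}
Let $V=\C^n$. A {\em symmetric subgroup} $K\subseteq GL(V)$ is one of
\[
\text{(R)}\ \ O(n),\qquad \text{(H)}\ \ Sp(n)\ \ (n\text{ even}),\qquad \text{(U)}\ \ GL(n_1)\times GL(n_2)\ \ (n_1+n_2=n).
\]
The corresponding real groups are $GL(n,\R)$, $GL(n/2,\HH)$ and $U(n_1,n_2)$. A Harish-Chandra module is a $(\gl(n),K)$-module of finite length, and $\Irr(K)$ is the set of classes of irreducible ones. The infinitesimal character $\nu(\pi)$ of $\pi\in\Irr(K)$ is a multiset of $n$ complex numbers, equal to $\{\frac{n-1}2,\ldots,\frac{1-n}2\}$ for the trivial module.

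Let $M$ be a Harish-Chandra module, and number the factors of $M\otimes V^{\otimes d}$ by $0,\ldots,d$. Let $\Omega=\sum e_{ij}\otimes e_{ji}$, let $s_{lk}$ be the flip of two factors, and put
\begin{equation}\label{eq:dots}
s_k=s_{k,k+1},\qquad x_k=\Omega_{0k}+\sum_{0<l<k}s_{lk}+\frac n2 .
\end{equation}
These endomorphisms define an action of the degenerate affine Hecke algebra $\mathsf H_d$ \cite{AS}. For an $\mathsf H_d$-module $N$, let $N^\flat$ be its twist by the automorphism $s_k\mapsto-s_k$, $x_k\mapsto-x_k$.

For a polynomial $f$, let $z_f$ be the element of the center $Z(\gl(n))$ of the enveloping algebra with eigenvalues $\sum_{c\in\nu}f(c)$. If $z_f^{(k)}$ denotes its action on the factors $0,\ldots,k$, then
\begin{equation}\label{eq:center}
z_f^{(k)}-z_f^{(k-1)}=f(x_k+\hf)-f(x_k-\hf).
\end{equation}
Indeed, it is enough to check this on finite-dimensional modules, where it follows from the Pieri rule.

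For $\tau\in\Irr(K)$, the {\em multiplicity space} of $\tau$ in $M$ is the value at $M$ of an exact functor to vector spaces whose dimension is the multiplicity of $\tau$. Such a functor is pro-represented by the projective cover of $\tau$, so the multiplicity space is well defined up to isomorphism as an $\operatorname{End}(M)$-module. We use the same term for modules over a finite-dimensional algebra, where this space is the image of a primitive idempotent.

Let $\Sigma_d(\pi)$ be the set of composition factors of $\pi\otimes V^{\otimes d}$. Let $N_d(\pi,\tau)$ be the multiplicity space of $\tau$ in $\pi\otimes V^{\otimes d}$, regarded as an $\mathsf H_d$-module.

\subsection{Kac modules and Jantzen filtrations}\label{sec:Kac}
Let $V_1=\C^m$ and $V_2=\C^n$, with symmetric subgroups $K_1$ and $K_2$ of any types, and put $K=K_1\times K_2$. Let $\ep=\pm$. We regard $V_1$ as even, and $V_2$ as even for $\ep=+$ and odd for $\ep=-$. Then
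\[
\mf g^\ep=\gl(V_1\oplus V_2)=\mf u^-\oplus\mf l\oplus\mf u,\qquad \mf l=\gl(m)\oplus\gl(n),\quad \mf u^-=V_1^*\otimes V_2,
\]
is $\gl(m+n)$ or $\gl(m|n)$. The irreducible $(\mf l,K)$-modules are the products $\pi=\pi_1\boxtimes\pi_2$ with $\pi_i\in\Irr(K_i)$. Let $|\pi|$ be the scalar by which the identity of $V_2$ acts on $\pi$.

The module $M^\ep(\pi)=U(\mf g^\ep)\otimes_{U(\mf l+\mf u)}\pi$ is graded by the eigenvalues of that element. Hence it has a unique irreducible quotient $L^\ep(\pi)$. The module $M^-(\pi)=\Lambda(\mf u^-)\otimes\pi$ is the {\em Kac module}. Taking $\mf u$-invariants shows that the $L^-(\pi)$ are exactly the irreducible $(\gl(m|n),K)$-modules (cf.~\cite{CM}). The real forms in the introduction arise when $K_1$ and $K_2$ have the same type.

Let $\pi_t=\pi\otimes\C[t]$, with the action of $\gl(m)$ twisted by $t\cdot\tr$. Let $M_t^\ep(\pi)$ be the module induced from $\pi_t$, and let $M_t^\ep(\pi)^\vee=\bigoplus_d\Hom(S^d\mf u,\pi_t)$ be the graded coinduced module, symmetric powers being taken in the super sense. The identity of $\pi_t$ extends uniquely to a homomorphism
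\[
\Sh:M_t^\ep(\pi)\longrightarrow M_t^\ep(\pi)^\vee .
\]
The {\em Jantzen filtration} of $M^\ep(\pi)$ consists of the images $M^k$ of $\Sh^{-1}(t^kM_t^\ep(\pi)^\vee)$ at $t=0$. We have $M^0/M^1=L^\ep(\pi)$. Put
\[
d^\ep_{\pi\tau}(q)=\sum_k[M^k/M^{k+1}:L^\ep(\tau)]\,q^k,\qquad
J^\ep_{\pi\tau}(q)=\sum_k[M^k/M^{k+1}:\tau]_{\mf l}\,q^k,
\]
where the second multiplicity is taken over $(\mf l,K)$. These matrices are {\em unitriangular}. By this we mean that the diagonal entries are $1$, that the other entries vanish unless $|\tau|-|\pi|\in\Z_{>0}$, and that each row has finitely many non-zero entries for each value of $|\tau|$. Clearly
\begin{equation}\label{eq:Jd}
d^\ep(q)=J^\ep(q)\,J^\ep(0)^{-1},\qquad d^\ep_{\pi\tau}\in q\Z_{\ge0}[q]\quad(\tau\ne\pi).
\end{equation}

\begin{lem}\label{lem:univ}
Let $|\tau|-|\pi|=d$. The polynomial $J^\ep_{\pi\tau}(q)$ is determined by $\pi_1$, $\tau_1$, and the space $N_d(\pi_2,\tau_2)$ equipped with the operators $\ep s_k$ and $\ep(x_k-\frac n2)$. The rule that determines it does not depend on $\ep$, $n$ or $K_2$.
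\end{lem}

\begin{proof}
We have $\pi\otimes(\mf u^-)^{\otimes d}=(\pi_1\otimes V_1^{*\otimes d})\boxtimes(\pi_2\otimes V_2^{\otimes d})$. Let $s_k^*$ and $y_k^*=\Omega_{0k}+\sum_{0<l<k}s_{lk}$ be the flips and Jucys-Murphy operators of the first factor. The symmetric group acts, with the sign rule, by $\sigma_k=s_k^*\otimes\ep s_k$. Identify $\mf u^*$ with $\mf u^-$ by the supertrace form. Then the components of degree $d$ of the source and the target of $\Sh$ both become the space of invariants of the $\sigma_k$, tensored with $\C[t]$.

The subalgebra $\mf u^-$ is abelian. So $e\in\mf u$ acts on $f_d\cdots f_1v$ by a sum of terms in which $f_k$ is removed and $[e,f_k]\in\mf l$ is applied to $f_{k-1}\cdots f_1v$. By invariance of the form, this is given by minus the Casimir tensor of $\mf l$, acting between the $k$th factor and the preceding ones. That tensor is $\Omega_{\gl(m)}+\ep\,\Omega_{\gl(n)}$. Therefore, up to an overall sign, $\Sh=\partial_1\partial_2\cdots\partial_d$ in degree $d$, where
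\begin{equation}\label{eq:Sh}
\partial_j=\sum_{k=1}^j\sigma_{j-1}\cdots\sigma_k\Big(t-y_k^*\otimes1-1\otimes\ep\big(x_k-\tfrac n2\big)\Big).
\end{equation}
The leading coefficient of $\Sh$ in $t$ is a non-zero scalar, so the filtration is finite in each degree. Finally, $M^k$ is the image at $t=0$ of the kernel of $\Sh$ modulo $t^k$. Its formation commutes with exact functors, and so it can be computed on the multiplicity spaces of $\tau_1$ and $\tau_2$.
\end{proof}

\subsection{The quantum group}\label{sec:Uq}
Let $U_q$ be the quantum group over $\mathbb Q(q)$ with generators $E_i,F_i,\mathsf K_i^{\pm1}$ for $i\in\C$, whose Dynkin diagram joins $i$ to $i+1$. Thus there is one component of type $A_\infty$ for each coset of $\Z$. We use the coproduct
\[
\Delta E_i=1\otimes E_i+E_i\otimes\mathsf K_i,\qquad \Delta F_i=F_i\otimes1+\mathsf K_i^{-1}\otimes F_i .
\]
Lusztig's quasi-$R$-matrix \cite[Theorem 4.1.2]{Lu} is the unique sum $\Theta=\sum_\beta\Theta_\beta$, with $\Theta_\beta\in U^+_\beta\otimes U^-_{-\beta}$ and $\Theta_0=1$, such that $\Delta(u)\Theta=\Theta\overline{\Delta}(u)$ for all $u$. It begins with
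\begin{equation}\label{eq:Theta}
\Theta=1-(q-q^{-1})\sum_iE_i\otimes F_i+\cdots .
\end{equation}
The natural module $\V$ has a basis $\{v_a\}_{a\in\C}$. We have $F_iv_{i-1/2}=v_{i+1/2}$ and $E_iv_{i+1/2}=v_{i-1/2}$, and these operators kill the other basis vectors. For $\la\in\C^r$ put $v_\la=v_{\la_1}\otimes\cdots\otimes v_{\la_r}$. We call $\la$ {\em antidominant} if $\la_k-\la_l\notin\Z_{>0}$ for $k<l$.

Let $\mathbf H_r$ be the locally unital Hecke algebra with orthogonal idempotents $1_c$, $c\in(\C/\Z)^r$, and generators $H_1,\ldots,H_{r-1}$. They satisfy the braid relations and
\[
H_k1_c=1_{s_kc}H_k,\qquad H_k^21_c=\big(1+\delta_{c_k,c_{k+1}}(q-q^{-1})H_k\big)1_c .
\]
It acts on $\V^{\otimes r}$ on the right. The idempotent $1_c$ selects the $v_\la$ with $\la$ in the class $c$, and
\[
v_\la H_k=\begin{cases}qv_\la,&\text{if }\la_k=\la_{k+1},\\ v_{s_k\la}+(q-q^{-1})v_\la,&\text{if }\la_k-\la_{k+1}\in\Z_{>0},\\ v_{s_k\la},&\text{otherwise.}\end{cases}
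\]
This action commutes with $U_q$. There is a unique antilinear involution $\psi_r$ of $\V^{\otimes r}$ that fixes $v_\la$ for antidominant $\la$ and satisfies $\psi_r(vH_k)=\psi_r(v)H_k^{-1}$. By \cite{FKK} and \cite[27.3]{Lu}, applied to each coset of $\Z$,
\begin{equation}\label{eq:psi}
\psi_{m+n}=\Theta\circ(\psi_m\otimes\psi_n).
\end{equation}

\subsection{Mixed $D$-modules}
We need a theory of weights for regular holonomic $D$-modules. For real infinitesimal characters one can use complex mixed Hodge modules, as in \cite{DV}. In general we use Mochizuki's algebraic mixed twistor $D$-modules of purely imaginary type \cite{Mo1,Mo2}. Twisted $D$-modules on a flag variety are regarded as monodromic $D$-modules on the base affine space. The following properties will be used.
\begin{itemize}
\item[(W1)] Every simple regular holonomic $D$-module underlies a pure object of weight $0$. Pure objects are semisimple, and the functors $\operatorname{gr}^W_k$ are exact.
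\item[(W2)] The standard functors lift to mixed objects. Smooth inverse images and proper direct images preserve purity, $f_!$ does not raise weights, and $f_*$ does not lower them.
\item[(W3)] Let $f$ be a regular function, $j$ the inclusion of $\{f\neq0\}$, and $\mc P$ a pure object of weight $0$ on this open set. The $k$th layer of the Jantzen filtration of $j_!\mc P$ defined by $j_!(\mc Pf^t)\to j_*(\mc Pf^t)$ is $\operatorname{gr}^W_{-k}j_!\mc P$.
\end{itemize}
Property (W3) is the principle behind \cite[Sections 4 and 5]{BB2}. On the kernel of $j_!\mc P\to j_*\mc P$, both filtrations are induced by the monodromy filtration of the unipotent nearby cycles.

\section{Lusztig-Vogan modules and canonical bases}\label{sec:LV}

\subsection{The modules $\mc M(Q)$}
Let $Q\subseteq GL(r)$ be an algebraic subgroup with finitely many orbits on the flag variety $X$. We index the sheaves of twisted differential operators $D_\la$ so that the global sections $\Gamma_\la$ have infinitesimal character $\{\la_1,\ldots,\la_r\}$ and are exact for antidominant $\la$. Tensoring with equivariant line bundles identifies the categories of $Q$-equivariant $D_\la$-modules for all $\la$ in a class $c\in(\C/\Z)^r$. Let $\mc L(Q)$ be the $\mathbb Q(q)$-space whose basis consists of the simple objects $\gamma$ of these categories, for all $c$.

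Let $p_k$ be the $\mathbb P^1$-fibration of $X$ attached to the wall $\la_k=\la_{k+1}$, and let $I_k$ be the corresponding $!$-intertwining functor. Let $\Des(\gamma)$ be the set of $k$ such that $c_k=c_{k+1}$ and $\gamma$ is an inverse image under $p_k$. Define
\[
H_k\gamma=\begin{cases}
-q^{-1}\gamma,&\text{if }k\in\Des(\gamma),\\
q\gamma+p_k^*p_{k*}\gamma[1],&\text{if }c_k=c_{k+1}\text{ and }k\notin\Des(\gamma),\\
I_k\gamma,&\text{if }c_k\ne c_{k+1}.
\end{cases}
\]
Give $\gamma$ weight $0$. In the second case $p_k^*p_{k*}\gamma[1]$ is a single $D$-module, pure of weight $1$, and it stands for the sum of its simple summands. In the third case the $!$- and $*$-intertwining functors agree and are exact equivalences, so $I_k\gamma$ is simple and pure of weight $1$.

For a mixed complex $\mc N$ put $[\mc N]=\sum_{i,k}(-1)^iq^{-k}\operatorname{gr}^W_kH^i(\mc N)\in\mc L(Q)$. When $c_k=c_{k+1}$ there is a triangle $\mc N\to I_k\mc N\to p_k^*p_{k*}\mc N[1]$. Checking on pure objects, we find in all cases that
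\begin{equation}\label{eq:intertw}
[I_k\mc N]=q^{-1}H_k[\mc N].
\end{equation}
Hence the $H_k$ satisfy the braid relations, and $\mc L(Q)$ is an $\mathbf H_r$-module. For symmetric $Q$ this is the Lusztig-Vogan module written in its Kazhdan-Lusztig basis, and the matrices of the $H_k$ are computed by the algorithm of \cite{LV,Vo}.

We define the $U_q$-module
\[
\mc M(Q)=\V^{\otimes r}\otimes_{\mathbf H_r}\mc L(Q).
\]
Let $\la$ be antidominant, with equal entries adjacent. The $\mathbf H_r$-module generated by $v_\la$ is induced from the character $H_k\mapsto q$ of the subalgebra generated by the $H_k$ with $\la_k=\la_{k+1}$. Hence $v_\la\otimes\gamma=0$ if $\Des(\gamma)$ contains such a $k$, and the remaining $v_\la\otimes\gamma$ form a basis of the corresponding summand of $\mc M(Q)$.

By localization \cite{BB1} and the translation principle, $\Gamma_\la(\gamma)$ vanishes under exactly the same condition, and the remaining $\Gamma_\la(\gamma)$ are the distinct irreducible $(\gl(r),Q)$-modules with this infinitesimal character. Intertwining functors for non-integral reflections preserve global sections. We may therefore identify
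\[
v_\la\otimes\gamma=\Gamma_\la(\gamma)\qquad(\la\text{ antidominant}).
\]
In this way the irreducible $(\gl(r),Q)$-modules form a basis of $\mc M(Q)$. The matrix of $H_k^{-1}$ on $\mc L(Q)$ is the bar of the matrix of $H_k$. So $v\otimes\gamma\mapsto\psi_r(v)\otimes\gamma$ is a well-defined antilinear involution of $\mc M(Q)$, and it fixes this basis.

\subsection{The canonical basis identity}
We return to the notation of Section \ref{sec:Kac}, and identify $\pi_1\boxtimes\pi_2$ with $\pi_1\otimes\pi_2\in\mc M(K_1)\otimes\mc M(K_2)$. Let $\Theta^\ep$ be obtained from $\Theta$ by the substitution
\begin{equation}\label{eq:subst}
F_i\longmapsto F_{\ep(i+m/2)+n/2}
\end{equation}
in the second tensor factor. Define a unitriangular matrix $R^\ep$ by $\Theta^\ep\pi=\sum_\tau R^\ep_{\pi\tau}\tau$. Our goal is the identity
\begin{equation}\label{eq:KL}
\overline{d^\ep_{\pi\tau}}=\sum_\upsilon R^\ep_{\pi\upsilon}\,d^\ep_{\upsilon\tau}
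\end{equation}
for $\ep=-$. We first treat the even case.

\begin{prop}\label{prop:even}
Identity \eqref{eq:KL} holds for $\ep=+$.
\end{prop}

\begin{proof}
Put $r=m+n$. Let $P=LU\subset GL(r)$ be the parabolic subgroup with Lie algebra $\mf l+\mf u$, and let $Q=KU$. The irreducible $(\gl(r),Q)$-modules are the $L^+(\pi)$.

{\em Step 1.} The $P$-orbits $j_w:X_w\hookrightarrow X$ are indexed by the minimal representatives $w$ of the cosets $(S_m\times S_n)w$. Each $X_w$ is an affine space bundle over the flag variety $X_1$ of $L$, and its fibers are the $U$-orbits. So $Q$ has finitely many orbits on $X$. The simple $Q$-equivariant objects on $X_w$ are the inverse images $\mc P_{w,\gamma}$ of the simple $K$-equivariant objects $\gamma=\gamma_1\boxtimes\gamma_2$ on $X_1$. We give them weight $0$.

The objects supported on the closed orbit $X_1$ span a copy of $\mc L(K_1)\otimes\mc L(K_2)$ in $\mc L(Q)$, with the twists of the two factors shifted by $n/2$ and $-m/2$. Applying the intertwining functors along a reduced word for $w$ takes $\gamma$ to $j_{w!}\mc P_{w,\gamma}$. By \eqref{eq:intertw},
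\begin{equation}\label{eq:standard}
H_{w^{-1}}\gamma=[j_{w!}\mc P_{w,\gamma}].
\end{equation}
These classes form a basis of $\mc L(Q)$, by triangularity. Thus $\mc L(Q)$ is induced from $\mathbf H_m\otimes\mathbf H_n$, and
\[
\mc M(Q)=\mc M(K_1)\otimes\mc M(K_2),
\]
with the indices of $U_q$ shifted as above. By \eqref{eq:psi}, the involution of $\mc M(Q)$ sends $\pi_1\otimes\pi_2$ to $\Theta^+(\pi_1\otimes\pi_2)$. It fixes every $L^+(\tau)$. So it is enough to prove that
\begin{equation}\label{eq:expand}
\pi_1\otimes\pi_2=\sum_\tau d^+_{\pi\tau}(q)\,L^+(\tau)\quad\text{in }\mc M(Q).
\end{equation}

Arrange the entries of $\nu(\pi_1)+\frac n2$ and $\nu(\pi_2)-\frac m2$ in an antidominant sequence $\la$. Among equal entries, put those of the first factor first. Let $w$ be the shuffle that moves the entries of the first factor to the front. Then $v_\la H_{w^{-1}}=v_{w\la}$. For a suitable $\gamma$ we get from \eqref{eq:standard} that
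\begin{equation}\label{eq:tensor}
\pi_1\otimes\pi_2=v_{w\la}\otimes\gamma=v_\la\otimes[j_{w!}\mc P],\qquad \mc P=\mc P_{w,\gamma}.
\end{equation}

{\em Step 2.} Let $\la^0=\la+N(1,2,\ldots,r)$, with $N$ a large integer, and let $\pi^0$ be the irreducible $(\mf l,K)$-module $v_{w\la^0}\otimes\gamma$. We identify the Jantzen filtration of $M^+(\pi^0)$.

On the preimage of $X_w$ in the base affine space there is a nowhere vanishing homogeneous function $f$ that transforms under $P$ by $\det_{V_1}$. The boundary of $X_w$ has pure codimension one, because it comes from the boundary of an affine Schubert cell of $P\backslash GL(r)$. Its components are Schubert divisors attached to roots $\alpha$ of $\mf u$. By Chevalley's formula, the order of $f$ along them is $\pm\langle\det_{V_1},\alpha^\vee\rangle=\pm1$, with a common sign. Schubert varieties are normal. So $f$ or $f^{-1}$ is regular on the closure and vanishes exactly on the boundary, and (W3) applies.

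By the usual description of standard modules under localization, $\Gamma_{\la^0}j_{w*}(\mc Pf^t)$ is the coinduced module $M^+_t(\pi^0)^\vee$, and by adjunction $\Gamma_{\la^0}j_{w!}(\mc Pf^t)$ is $M_t^+(\pi^0)$. Here we complete at $t=0$ and change the sign of $t$ if necessary. The natural map between them is invertible on $\pi^0_t$, so it is $\Sh$ up to a unit. Hence the $k$th Jantzen layer of $M^+(\pi^0)$ is $\Gamma_{\la^0}(\operatorname{gr}^W_{-k}j_{w!}\mc P)$.

{\em Step 3.} Let $T$ be the translation functor from $\la^0$ to $\la$, so that $T\Gamma_{\la^0}=\Gamma_\la$. It is also defined over $\C[[t]]$. By Jantzen's lemma on extremal weights, it takes the module induced or coinduced from $\tau_t$ to the one induced or coinduced from $(T_{\mf l}\tau)_t$, where $T_{\mf l}$ is the corresponding translation functor for $\mf l$. We have $T_{\mf l}\pi^0=\pi$. So $T(\Sh)=c(t)\Sh$ for a scalar series $c(t)$, and $c(0)\ne0$ if and only if $TL^+(\pi^0)\neq0$.

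Now $L^+(\pi)=TL^+(\tau)$ for some composition factor $L^+(\tau)$ of $M^+(\pi^0)$. Since $L^+(\pi)$ is then a quotient of $M^+(T_{\mf l}\tau)$, we have $T_{\mf l}\tau=\pi$. Among all $\tau$ with this property, the real part of $|\tau|$ is largest for $\pi^0$, by our convention on equal entries. On the other hand, $|\tau|-|\pi^0|\in\Z_{>0}$ unless $\tau=\pi^0$. Hence $\tau=\pi^0$, and $c(0)\neq0$.

It follows that the $k$th Jantzen layer of $M^+(\pi)$ is $\Gamma_\la(\operatorname{gr}^W_{-k}j_{w!}\mc P)$. Together with \eqref{eq:tensor}, this gives \eqref{eq:expand}.
\end{proof}

As a consequence, the action of $F_i$ can be described without geometry.

\begin{cor}\label{cor:Jordan}
Let $K\subseteq GL(n)$ be symmetric and $\pi,\tau\in\Irr(K)$. Let $n_k$ be the number of Jordan blocks of $x_1$ on $N_1(\pi,\tau)$ of size $k$ and eigenvalue $i$. Then the coefficient of $\tau$ in $F_i\pi$ is $\sum_kn_k[k]$.
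\end{cor}

\begin{proof}
Take $\ep=+$, $m=1$, $K_1=O(1)$ and $K_2=K$. Let $\chi$ be a character with $\nu(\chi)=\{i-\frac n2\}$, and put $\chi'=\chi\otimes V_1^*$. By \eqref{eq:Sh}, the map $\Sh$ for $\chi\boxtimes\pi$ is $t-(x_1-i)$ in degree one. On a Jordan block of size $k$ and eigenvalue $i$, its elementary divisors are $1,\ldots,1,t^k$. So the entry of $d^+$ at $(\chi\boxtimes\pi,\chi'\boxtimes\tau)$ is $d=\sum_kn_kq^k$. By \eqref{eq:Theta} and Proposition \ref{prop:even}, the required coefficient is $(d-\bar d)/(q-q^{-1})$.
\end{proof}

\section{Sign twists of Harish-Chandra modules}\label{sec:twist}

In this section $K\subseteq GL(V)$ is a symmetric subgroup, with $V=\C^n$, and $\mf g=\gl(n)=\mf k\oplus\mf p$ is the Cartan decomposition.

\subsection{Spaces of invariants}
For $a\ge0$ consider the exact functor
\[
\F_a(M)=(M\otimes V^{\otimes a})^K=\Hom_{\mf g,K}(P_a,M),\qquad P_a=U(\mf g)\otimes_{U(\mf k)}V^{*\otimes a}.
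\]
The space $\mc A_{ba}=\Hom_{\mf g,K}(P_b,P_a)$ maps $\F_a(M)$ to $\F_b(M)$. The $P_a$ are projective. Hence for irreducible $\pi$ we have
\begin{equation}\label{eq:cyclic}
\mc A_{ba}v=\F_b(\pi)\qquad\text{for every }0\ne v\in\F_a(\pi),
\end{equation}
and the $\mc A_{aa}$-module $\F_a(\pi)$, if it is non-zero, is irreducible and determines $\pi$.

Besides $s_k$ and $x_k$ we have the following operators on these spaces.

In types R and H put $\eta=1$ and $\eta=-1$, respectively. Regard $V$ as even or odd accordingly, so that the $K$-invariant form is supersymmetric in both cases. The form and its inverse give contractions $\F_a\to\F_{a-2}$ and insertions $\F_a\to\F_{a+2}$ at two adjacent factors. With the operators $\eta s_k$ they define an action of the Brauer category with loop value $\eta n$. Let $e_k$ be contraction followed by insertion at the factors $k,k+1$.

In type U let $\iota_0=\operatorname{diag}(1_{n_1},-1_{n_2})$, let $\iota$ be its action on the last factor, and put $\kappa=n_2-n_1$. The Casimir tensor of $\mf k$, acting between the last factor and the whole tensor product, kills the invariants. This says that
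\[
\iota x_a+x_a\iota=\kappa\quad\text{on }\F_a(M).
\]
Also $\iota$ commutes with $x_k$ for $k<a$, and together with the $s_k$ it defines an action of the hyperoctahedral group. These are the relations of the graded Hecke algebra $\mathsf B_a^\kappa$ of type $B$ (cf.~\cite{EFM,CT}). Changing the signs of all $s_k$ and $x_k$ turns a $\mathsf B_a^\kappa$-module $S$ into a $\mathsf B_a^{-\kappa}$-module $S^\flat$.

\begin{lem}\label{lem:full}
The action of $\mc A_{aa}$ is generated by $Z(\mf g)$, the $s_k$, the $x_k$, and the $e_k$ (types R, H) or $\iota$ (type U). In types R and H, the action of $\mc A_{ba}$ is spanned over $Z(\mf g)$ by composites of the $s_k$, the $x_k$, contractions and insertions.
\end{lem}

\begin{proof}
For the PBW filtration, $\operatorname{gr}\mc A_{ba}$ is the space of $K$-equivariant polynomial maps $\mf p\to\Hom(V^{\otimes a},V^{\otimes b})$. By the first fundamental theorem of invariant theory, it is spanned by Brauer diagrams (permutations in type U) whose strands carry words, multiplied by traces of words. These are words in $Y\in\mf p$ and its adjoint (in $Y$ and $\iota_0$ in type U).

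Now $Y$ is self-adjoint in types R and H. In type U it anticommutes with $\iota_0$, so that $\tr(\iota_0Y^j)=0$ for $j>0$. The symbol of $x_k$ is $Y$ on the $k$th strand, and the $\tr Y^j$ are symbols of central elements. The lemma follows by induction on the degree.
\end{proof}

Fix an integer $A$. For $0\le d<A$, let $\mc C_d$ be the algebra of operators on $\F_A(M)$ generated by
\begin{itemize}
\item the symmetric polynomials in $x_1,\ldots,x_d$,
\item the $x_k$ and $s_k$ with $k>d$,
\item the $e_k$ with $k>d$ (types R, H), or $\iota$ (type U).
\end{itemize}
Then $\mc C_{d+b}\subseteq\mc C_d$. The copy of $\mathsf H_b$ attached to the factors $d+1,\ldots,d+b$ acts through $\mc C_d$ and commutes with $\mc C_{d+b}$.

\begin{lem}\label{lem:recover}
Let $\pi\in\Irr(K)$. The map $\tau\mapsto\F_{A-d}(\tau)$ is a bijection from the set $\{\tau\in\Sigma_d(\pi)\mid\F_{A-d}(\tau)\ne0\}$ onto the set of composition factors of the $\mc C_d$-module $\F_A(\pi)$. If $\tau\in\Sigma_d(\pi)$ and $\upsilon\in\Sigma_{d+b}(\pi)$ belong to these sets, then the multiplicity space of $\F_{A-d-b}(\upsilon)$ in $\F_{A-d}(\tau)$ is isomorphic to $N_b(\tau,\upsilon)$ as an $\mathsf H_b$-module.
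\end{lem}

\begin{proof}
We have $\F_A(\pi)=\F_{A-d}(\pi\otimes V^{\otimes d})$. By \eqref{eq:center}, the image of $Z(\mf g)$ in $\operatorname{End}(\pi\otimes V^{\otimes d})$ consists of the symmetric polynomials in $x_1,\ldots,x_d$. By Lemma \ref{lem:full}, $\mc C_d$ is therefore the image of $\mc A_{A-d,A-d}$. This proves the first assertion. The second follows from $\F_{A-d}(\tau)=\F_{A-d-b}(\tau\otimes V^{\otimes b})$ and the definition of multiplicity spaces.
\end{proof}

The next lemma constructs modules with a prescribed first space of invariants. In type U it is essentially the computation of principal series in \cite{CT}.

\begin{lem}\label{lem:exist}
Let $S$ be an irreducible module over $\mathsf H_a$ (types R, H) or over $\mathsf B_a^\kappa$ with $\kappa\in\Z$ (type U). Let $(j_1,\ldots,j_a)$ be a joint eigenvalue of $x_1,\ldots,x_a$ on $S^*$. In each of the following cases there is an irreducible Harish-Chandra module $\xi$ of the indicated type such that $\F_a(\xi)\cong S$ and $\F_e(\xi)=0$ for $e<a$.
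\begin{itemize}
\item[(R)] $\nu(\xi)=\{j_k-\hf\}_{k}\sqcup\nu^0$, where $\nu^0$ is any given multiset.
\item[(H)] $\nu(\xi)=\{j_k-\hf,\,j_k+\frac32\}_k\sqcup\nu^0$, where $\nu^0$ is any given union of pairs $\{c,c+1\}$.
\item[(U)] $n=2a+|\kappa|$ and $n_2-n_1=\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
A minimal parabolic subgroup of the real group has Levi subgroup $GL(1,\R)^n$, $GL(1,\HH)^{n/2}$ or $GL(1,\C)^a\times U(|\kappa|)$. It preserves a flag $V=V^0\supset\cdots\supset V^a$ in which $V^{k-1}/V^k$ is a natural module of the $k$th factor, of dimension $1$, $2$ or $1$.

Choose an irreducible representation $\zeta$ of the Levi subgroup as follows. For $k\le a$, its restriction to the maximal compact subgroup of the $k$th factor is dual to $V^{k-1}/V^k$. On the maximal compact subgroups of the other factors it is trivial. Let $\zeta_0=\zeta$, and let $\zeta_k$ be the summand of $\zeta_{k-1}\otimes V^{k-1}/V^k$ that is trivial on the $k$th compact factor. Passing from $\zeta_{k-1}$ to $\zeta_k$ raises one entry of the infinitesimal character by $1$. We choose the continuous parameters so that this entry is $j_k-\hf$, and so that in types R and H the other factors contribute $\nu^0$. Let $I_k=\Ind\zeta_k$ (normalized induction).

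By Frobenius reciprocity, $\F_e(I_0)$ is the space of invariants of the compact part of the Levi subgroup in $\zeta\otimes V^{\otimes e}$. It vanishes for $e<a$. For $e=a$, each of the first $a$ factors of the group must be matched with exactly one tensor factor. In type U there are two lines of $V$ available for each of them, and these are exchanged by $\iota_0$. Thus $\F_a(I_0)$ is a direct sum of lines permuted simply transitively by $W$, where $W$ is the symmetric group (types R, H) or the hyperoctahedral group (type U).

Consider the quotient $\Ind(\zeta_{k-1}\otimes V/V^k)$ of $I_{k-1}\otimes V$. It contains $I_k$. The rest of it is filtered by modules induced from representations that are non-trivial on more than $a-k$ compact factors, and these are killed by $\F_{a-k}$. We obtain surjections
\[
\F_a(I_0)\to\F_{a-1}(I_1)\to\cdots\to\F_0(I_a)=\C .
\]
Their composite $\phi$ is the projection onto one of the lines above, and $\phi\circ x_k=j_k\phi$ by \eqref{eq:center}. So $\phi$ gives an injective map from $\F_a(I_0)$ to the module coinduced from the character $(j_1,\ldots,j_a)$ of $\C[x_1,\ldots,x_a]$. Both have dimension $|W|$, so this map is an isomorphism. The module $S$ embeds in the coinduced module. By Lemma \ref{lem:full}, $\F_a$ takes each composition factor of $I_0$ to zero or to an irreducible module over the Hecke algebra, because the $e_k$ act by zero. One of these composition factors is the required $\xi$.
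\end{proof}

\subsection{Interpolation in the rank}
In this subsection $K$ has type R or H. For $\pi\in\Irr(K)$ put
\[
\varphi_\pi(v)=\prod_{c\in\nu(\pi)}\frac{v-c+\frac12}{v-c-\frac12}.
\]
A {\em word from $a$ to $b$} is a formal composite of letters, standing for the operators $\eta s_k$, $\eta x_k$, contractions and insertions, that leads from $\F_a$ to $\F_b$. The same word can be evaluated in both types and in every rank.

\begin{lem}\label{lem:straight}
To each word $\omega$ from $a$ to $a$ one can attach an element $\langle\omega\rangle$ of $\mathsf H_a\otimes\C[\varphi_1,\varphi_2,\ldots]$ with the following property. Let $\pi$ be an irreducible module of type R or H and of any rank, with $\F_e(\pi)=0$ for $e<a$. Then $\omega$ acts on $\F_a(\pi)$ as $\langle\omega\rangle$, where the generators of $\mathsf H_a$ act by $\eta s_k$ and $\eta x_k$, and $\varphi_j$ is the coefficient of $v^{-j}$ in $\varphi_\pi(\eta v)$.
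\end{lem}

\begin{proof}
We straighten diagrams, in the manner of \cite{Na}. Put $Y_k=\eta\,\Omega_{0k}$. Let $b_j\in Z(\mf g)$ be the supertrace over $V$ of $(\eta\,\Omega)^j$, so that $b_0=\eta n$. By \eqref{eq:dots} we may write $\omega$ in terms of $b_0$, Brauer diagrams, and the $Y_k$, which we draw as dots on strands.

A dot commutes with all operations on other strands, and it passes through crossings. The commutator $[Y_k,Y_l]$ is $(Y_k-Y_l)\,\eta s_{kl}$, up to a fixed sign. Let $Y_k^*$ be the adjoint of $Y_k$ in the $k$th factor. The Casimir tensor of $\mf k$, acting between the $k$th factor and the whole tensor product, kills the invariants. Hence on every $\F_e(\pi)$ we have
\[
Y_k^*=Y_k+\sum_{l\neq 0,k}(\eta s_{kl}-e_{kl})+b_0-1,
\]
where $e_{kl}$ is contraction followed by insertion at the factors $k,l$. So, modulo diagrams with fewer dots, dots commute with each other and slide around cups and caps. The coefficients in these relations are polynomials in $b_0$ that do not depend on $\eta$. A closed loop with $j$ consecutive dots equals $b_j$.

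By induction on the number of dots, $\omega$ becomes a combination of Brauer diagrams with dots only at their end points, with universal coefficients in $\C[b_0,b_1,\ldots]$. A diagram that is not a permutation factors through $\F_{a-2}(\pi)=0$. The others define elements of $\mathsf H_a\otimes\C[b_0]$. Finally, the Perelomov-Popov formula \cite{PP} for the Casimir elements of $\gl(n)$ reads
\[
1+\sum_{j\ge0}b_ju^{-j-1}=\varphi_\pi\big(\eta(u+b_0/2)\big).
\]
It shows that $b_0=\varphi_1$, and that every $b_j$ is a universal polynomial in the $\varphi_i$.
\end{proof}

Fix $\pi\in\Irr(K)$ and an integer $C>0$. For $z=(\alpha_1,\beta_1,\ldots,\alpha_C,\beta_C)\in\C^{2C}$ put
\[
\varphi_z(v)=\varphi_\pi(v)\prod_{i=1}^C\frac{v-\alpha_i}{v-\beta_i}.
\]
Let $Z_+$ be the set of $z$ such that $r_i=\beta_i-\alpha_i\in2\Z_{>0}$ for all $i$, and such that the numbers $\alpha_i+\hf$ are incongruent modulo $\Z$ to each other and to the entries of $\nu(\pi)$. This set is Zariski dense in $\C^{2C}$.

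For $z\in Z_+$, let $\chi_i$ be the character of $GL(r_i,\R)$, respectively $GL(r_i/2,\HH)$, that is trivial on the maximal compact subgroup and has infinitesimal character $\{\alpha_i+\hf,\ldots,\beta_i-\hf\}$. For a Harish-Chandra module $M$, define by normalized parabolic induction
\[
M_z=\Ind(M\boxtimes\chi_1\boxtimes\cdots\boxtimes\chi_C).
\]
This is a module of the same type, for the space $V_z=V\oplus\bigoplus_i\C^{r_i}$. We choose the parabolic subgroup so that it preserves $V$.

\begin{lem}\label{lem:generic}
Let $z\in Z_+$, $\tau\in\Sigma_d(\pi)$ and $\upsilon\in\Sigma_{d+b}(\pi)$.
\begin{itemize}
\item[(1)] The $\mathsf H_e$-module $\F_e(\tau)$ embeds in $\F_e(\tau_z)$. They are equal if $\F_{e'}(\tau)=0$ for all $e'<e$. The dimension of $\F_e(\tau_z)$ is bounded independently of $z$.
\item[(2)] The modules $\tau_z$ are irreducible and pairwise non-isomorphic, and $\varphi_{\pi_z}=\varphi_z$.
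\item[(3)] $N_b(\tau_z,\upsilon_z)\cong N_b(\tau,\upsilon)$.
\end{itemize}
\end{lem}

\begin{proof}
The inclusion $V\subset V_z$ gives an embedding
\begin{equation}\label{eq:embed}
(\tau\otimes V^{\otimes e})_z\hookrightarrow\tau_z\otimes V_z^{\otimes e}.
\end{equation}
It commutes with the $s_k$. It commutes with the $x_k$ by \eqref{eq:center}, because the center acts on an induced module through the Harish-Chandra homomorphism. Taking invariants gives the embedding in (1). By Frobenius reciprocity, $\F_e(\tau_z)$ is the space of invariants in $\tau\otimes V_z^{\otimes e}$ of $K\times\prod_iO(r_i)$, respectively $K\times\prod_iSp(r_i)$. The rest of (1) follows from the first fundamental theorem.

No root of the nilradical is integral on the infinitesimal character of the inducing module. Under this condition parabolic induction preserves irreducibility \cite{SV,Re}. By (1), $\tau_z$ determines the first non-zero $\F_e(\tau)$ as an $\mathsf H_e$-module. It also determines $\nu(\tau)$, and so it determines $\tau$, by Lemma \ref{lem:full}. The formula for $\varphi_{\pi_z}$ is a telescoping product. This proves (2).

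In every composition factor of the cokernel of \eqref{eq:embed}, some entry coming from one of the $\chi_i$ has been raised. So $\upsilon_z$ does not occur in this cokernel, and (3) follows from (2) and the exactness of induction.
\end{proof}

\subsection{Existence of sign twists}
We now allow $K$ to be of any type.

\begin{thm}\label{thm:twist}
Let $\pi\in\Irr(K)$ and $D\ge0$. There exist a symmetric subgroup $K'\subseteq GL(n')$, a module $\pi'\in\Irr(K')$, and injections $\Sigma_d(\pi)\to\Sigma_d(\pi')$, $\tau\mapsto\tau'$, for $0\le d\le D$, such that
\[
N_b(\tau',\upsilon')\cong N_b(\tau,\upsilon)^\flat\qquad\text{for all }\tau\in\Sigma_d(\pi),\ \upsilon\in\Sigma_{d+b}(\pi),\ d+b\le D .
\]
If $K$ has type R, H or U, then $K'$ has type H, R or U, respectively. In type U we have $n'\equiv n\pmod2$.
\end{thm}

\begin{proof}
We may choose $A>D$ such that $\F_{A-d}(\tau)\ne0$ for all $\tau\in\Sigma_d(\pi)$ and $d\le D$. In types R and H, any large $A$ such that $-1\in K$ acts on $\pi$ by $(-1)^A$ will do. In type U we first tensor $\pi$ with a large negative power of the determinant, so that each of these $\tau$ contains the dual of a polynomial $K$-module. Then $A$ is determined by the central character. This twist adds a constant to all $x_k$, which is compensated at the end by a twist of $\pi'$.

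Consider a finite-dimensional space $E$ with operators $s_k$, $x_k$, and $e_k$ or $\iota$, indexed as on $\F_A(\pi)$. Define the algebras $\mc C_d$ as before. We call $E$ a {\em model} if the commutation relations noted before Lemma \ref{lem:recover} hold, and if there are irreducible $\mc C_d$-subquotients $E_\tau$ of $E$, for $\tau\in\Sigma_d(\pi)$ and $d\le D$, with the following properties:
\begin{itemize}
\item for each $d$ the $E_\tau$ are pairwise non-isomorphic;
\item the multiplicity space of $E_\upsilon$ in $E_\tau$, with the operators attached to the factors $d+1,\ldots,d+b$, is isomorphic to $N_b(\tau,\upsilon)$.
\end{itemize}
By Lemma \ref{lem:recover}, $\F_A(\pi)$ is a model. Changing the signs of the $s_k$ and $x_k$ does not change the algebras $\mc C_d$. So, by the same lemma, it suffices to find an irreducible $\pi'$ such that $\F_A(\pi')^\flat$ is a model.

{\em Case (1): type U.} By Lemma \ref{lem:full}, $\F_A(\pi)$ is an irreducible $\mathsf B_A^\kappa$-module. Lemma \ref{lem:exist} gives $\pi'$ with $\F_A(\pi')\cong\F_A(\pi)^\flat$ and $n'=2A+|\kappa|$, as required.

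{\em Case (2): types R and H.} Let $a$ be minimal with $S=\F_a(\pi)\ne0$. By Lemma \ref{lem:full}, $S$ is an irreducible $\mathsf H_a$-module. Apply Lemma \ref{lem:exist} to $S^\flat$ in the other of the two types, and let $\nu^1$ be the part of the infinitesimal character that is prescribed there by the $j_k$. Write
\[
\nu(\pi)\sqcup(-\nu^1)=\{c_1,\ldots,c_C\}.
\]
We use this $C$ in the definition of $\varphi_z$ and $Z_+$.

We first construct a family of spaces $E(z)$, for $z\in\C^{2C}$. For a word $\omega$ from $a$ to $a$, let $\langle\omega\rangle_z\in\operatorname{End}S$ be the value of $\langle\omega\rangle$ at the operators $\eta s_k,\eta x_k$ of $S$ and the coefficients of $\varphi_z(\eta v)$. Let $E^\infty$ be the direct sum of copies $\omega\otimes S$ of $S$, indexed by the words $\omega$ from $a$ to $A$. Each word $\omega'$ from $A$ to $a$ defines a linear map
\begin{equation}\label{eq:gram}
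E^\infty\to S,\qquad \omega\otimes y\mapsto\langle\omega'\omega\rangle_z\,y .
\end{equation}
Let $E(z)$ be the quotient of $E^\infty$ by the common kernel of these maps. Composing words with letters defines operators $\eta s_k$, $\eta x_k$ and $e_k$ on $E(z)$. By \eqref{eq:cyclic} and Lemmas \ref{lem:full} and \ref{lem:straight}, the following holds for an irreducible module $\xi$ with $\F_e(\xi)=0$ for $e<a$.
\begin{itemize}
\item[(a)] If $\xi$ has the same type as $\pi$, $\F_a(\xi)\cong S$ and $\varphi_\xi(v)=\varphi_z(v)$, then $E(z)\cong\F_A(\xi)$.
\item[(b)] If $\xi$ has the other type, $\F_a(\xi)\cong S^\flat$ and $\varphi_\xi(-v)=\varphi_z(v)$, then $E(z)\cong\F_A(\xi)^\flat$.
\end{itemize}

Let $z\in Z_+$. By (a) and Lemma \ref{lem:generic} we have $E(z)\cong\F_A(\pi_z)$. By Lemmas \ref{lem:recover} and \ref{lem:generic}, this space is a model, and its dimension is bounded independently of $z$.

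The maps \eqref{eq:gram} together form an infinite matrix whose entries are polynomials in $z$ and whose rank is $\dim E(z)$. Since $Z_+$ is Zariski dense, all sufficiently large minors vanish identically. Choose a non-zero minor of maximal size, and let $Z^\circ$ be the open set on which it does not vanish. On $Z^\circ$ its columns give a basis of $E(z)$. By Cramer's rule the matrices of $s_k$, $x_k$ and $e_k$ in this basis are regular functions of $z$.

For matrices of a fixed size, being a model is a constructible condition. Indeed, each $\mc C_d$ is spanned by the products of bounded length of finitely many generators. So the condition is expressed by polynomial equations and inequations, with quantifiers over finitely many matrices describing subspaces, idempotents and isomorphisms, and Chevalley's theorem applies. The condition holds on the dense set $Z_+\cap Z^\circ$. Hence {\em $E(z)$ is a model for all $z$ in a non-empty Zariski open set.}

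This open set contains a point of the form
\[
\alpha_i=c_i+\hf+2N_i,\qquad\beta_i=c_i-\hf-2N_i'\qquad(N_i,N_i'\in\Z_{>0}),
\]
because such points are Zariski dense. Note that the ``ranks'' $\beta_i-\alpha_i$ are now negative. Let $\nu^0$ be the multiset of the numbers $-(c_i+l)$, where $1\le i\le C$, $-2N_i'\le l\le2N_i$ and $l\ne0$. It is a union of pairs $\{c,c+1\}$. Lemma \ref{lem:exist} gives an irreducible $\pi'$ of the other type with $\nu(\pi')=\nu^1\sqcup\nu^0$, with $\F_a(\pi')\cong S^\flat$, and with $\F_e(\pi')=0$ for $e<a$. By construction,
\[
\nu(\pi)\sqcup(-\nu(\pi'))=\bigsqcup_{i=1}^C\{\beta_i+\hf,\ldots,\alpha_i-\hf\}.
\]
Therefore $\varphi_\pi(v)/\varphi_{\pi'}(-v)=\prod_i(v-\beta_i)/(v-\alpha_i)$, that is, $\varphi_{\pi'}(-v)=\varphi_z(v)$. By (b), $\F_A(\pi')^\flat\cong E(z)$ is a model.
\end{proof}

\section{A proof of the character formula}\label{sec:proof}

We use the notation of Section \ref{sec:Kac} with $\ep=-$, and write $L(\pi)=L^-(\pi)$. Complete $\mc M(K_1)\otimes\mc M(K_2)$ by allowing sums $\sum a_\tau\tau$ in which $|\tau|$ ranges over finitely many sets $c+\Z_{\ge0}$, with finitely many terms for each value of $|\tau|$. Let $\psi$ be the continuous antilinear operator with $\psi(\pi)=\Theta^-\pi$.

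\begin{thm}\label{thm:main}
Let $K_1\subseteq GL(m)$ and $K_2\subseteq GL(n)$ be symmetric subgroups.
\begin{itemize}
\item[(1)] For each $\pi\in\Irr(K_1)\times\Irr(K_2)$, the completed tensor product contains a unique $\psi$-invariant element
\[
\sum_\tau\ell_{\pi\tau}(q)\,\tau\qquad\text{with }\ell_{\pi\pi}=1\text{ and }\ell_{\pi\tau}\in q\Z[q]\text{ for }\tau\ne\pi .
\]
\item[(2)] The inverse of the matrix $(\ell_{\pi\tau}(q))$ is the matrix $(d^-_{\pi\tau}(q))$ of graded composition multiplicities in the Jantzen filtrations of the Kac modules over $\gl(m|n)$.
\end{itemize}
\end{thm}

\begin{proof}
It is enough to prove \eqref{eq:KL} for $\ep=-$. Indeed, if $\overline{d^-}=R^-d^-$, then $\ell=(d^-)^{-1}$ satisfies $\overline\ell R^-=\ell$, so its rows are $\psi$-invariant. They have the required form by \eqref{eq:Jd}. They are unique: in the difference of two solutions, a non-zero coefficient with minimal real part of $|\tau|$ would be a bar-invariant element of $q\Z[q]$.

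Fix $\pi$ and $D\ge0$. We prove \eqref{eq:KL} for this $\pi$ and all $\tau$ with $|\tau|-|\pi|\in\{0,\ldots,D\}$. Apply Theorem \ref{thm:twist} to $\pi_2$, and tensor all the resulting $\gl(n')$-modules with the character $\frac{n+n'}2\tr$. This is allowed in types R and H because the trace vanishes on $\mf k'$, and in type U because $n+n'$ is even. We keep the notation $\tau_2\mapsto\tau_2'$ for the twisted modules. There are now isomorphisms
\begin{equation}\label{eq:match}
N_b(\tau_2',\upsilon_2')\cong N_b(\tau_2,\upsilon_2),\qquad s_k\leftrightarrow-s_k,\quad x_k-\tfrac{n'}2\leftrightarrow-\big(x_k-\tfrac n2\big).
\end{equation}

We claim that the image of $\tau_2\mapsto\tau_2'$ has the following property.
\begin{itemize}
\item[($*$)] If $\xi\in\Sigma_d(\pi_2')$ is not in the image and $d+b\le D$, then no element of $\Sigma_b(\xi)$ is in the image.
\end{itemize}
For $\upsilon_2\in\Sigma_{d+b}(\pi_2)$ we have
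\[
\dim N_{d+b}(\pi_2',\upsilon_2')=\sum_{\xi\in\Sigma_d(\pi_2')}\dim N_d(\pi_2',\xi)\cdot\dim N_b(\xi,\upsilon_2').
\]
By \eqref{eq:match} and the same identity for $\pi_2$, the terms with $\xi$ in the image already add up to the left-hand side. So the other terms vanish, which proves ($*$).

Let $I=\Irr(K_1)\times\bigsqcup_{d\le D}\Sigma_d(\pi_2)$, and let $I'$ be its image under $\tau\mapsto\tau'=\tau_1\boxtimes\tau_2'$. We compare the matrices $J^-,d^-,R^-$ for $\gl(m|n)$ and $K_1\times K_2$ with the matrices $J^+,d^+,R^+$ for $\gl(m+n')$ and $K_1\times K'$.

In each of these matrices the $(\tau,\upsilon)$-entry vanishes unless $\upsilon_2\in\Sigma_b(\tau_2)$, where $b=|\upsilon|-|\tau|$. This is clear for $J^\pm$ and $d^\pm$, and for $R^\pm$ it follows from Corollary \ref{cor:Jordan}. Consequently, restriction to $I\times I$ respects products and inverses of the matrices with sign $-$. By ($*$), restriction to $I'\times I'$ does the same for the matrices with sign $+$.

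Let $\tau,\upsilon\in I$. By Lemma \ref{lem:univ} and \eqref{eq:match}, we have $J^-_{\tau\upsilon}(q)=J^+_{\tau'\upsilon'}(q)$. Hence \eqref{eq:Jd} gives
\[
d^-_{\tau\upsilon}=d^+_{\tau'\upsilon'} .
\]
By Corollary \ref{cor:Jordan} and \eqref{eq:match} with $b=1$, the coefficient of $\upsilon_2$ in $F_{-c+n/2}\,\tau_2$ equals that of $\upsilon_2'$ in $F_{c+n'/2}\,\tau_2'$, for every $c\in\C$. By ($*$), the same is true for monomials in these generators. Taking $c=i+m/2$ and comparing with \eqref{eq:subst}, we obtain
\[
R^-_{\tau\upsilon}=R^+_{\tau'\upsilon'} .
\]
Proposition \ref{prop:even} for $\gl(m+n')$ now shows that $\overline{d^-}=R^-d^-$ on $I\times I$. For $\tau\notin I$ in the range considered, both sides of \eqref{eq:KL} vanish. This completes the proof.
\end{proof}

The character of a Harish-Chandra supermodule is by definition the distribution character of its restriction to the even subgroup. The restriction of $M^-(\tau)$ is $\Lambda(\mf u^-)\otimes\tau$. Setting $q=1$ in Theorem \ref{thm:main}, we obtain the following finite formula.

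\begin{cor}\label{cor:char}
Let $L(\pi)$ be an irreducible Harish-Chandra module over one of the supergroups $GL(m|n,\R)$, $GL(\frac m2|\frac n2,\HH)$ or $U(m_1,m_2|n_1,n_2)$. Then
\[
\ch L(\pi)=\sum_{d=0}^{mn}\ \sum_{b=0}^{d}\ \sum_{|\tau|=|\pi|+b}\ell_{\pi\tau}(1)\,\ch\Lambda^{d-b}(\mf u^-)\,\ch\tau .
\]
The super character is obtained by inserting the sign $(-1)^d$.
\end{cor}

\begin{rem}
Every ingredient of this formula can be computed in finitely many steps. The characters $\ch\tau$ and the action of $U_q$ on $\mc M(K_i)$ are given by \cite{LV,Vo}. Only the $\Theta_\beta$ of height at most $mn$ are needed. Identity \eqref{eq:KL} expresses $\overline{d^-_{\pi\tau}}-d^-_{\pi\tau}$ through entries with smaller $|\tau|-|\pi|$, and this determines $d^-_{\pi\tau}\in q\Z[q]$.

If $K=GL(m)\times GL(n)$, then $\mc M(K_1)$ and the twisted $\mc M(K_2)$ are quantum exterior powers of the natural module of type $A_\infty$ and of its dual. This is the case treated in \cite{Br}.
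\end{rem}

\begin{example}
Consider $GL(2|1,\R)$. Let $\xi$, $\mathbf 1$ and $\operatorname{sgn}$ be the discrete series and the two characters of $GL(2,\R)$ with infinitesimal character $\{-\hf,\hf\}$. In $\mc L(O(2))$ we have $H_1\xi=q\xi+\mathbf 1+\operatorname{sgn}$. Let $\pi_1=v_{(1/2,1/2)}\otimes\xi$ be the limit of discrete series. Then
\[
E_0\pi_1=v_{(-1/2,1/2)}\otimes(H_1+q^{-1})\xi=[2]\,\xi+\mathbf 1+\operatorname{sgn}.
\]
Let $\pi=\pi_1\boxtimes V_2^*$. By \eqref{eq:Theta} and \eqref{eq:KL}, the modules $L(\xi\boxtimes\mathbf 1)$, $L(\mathbf 1\boxtimes\mathbf 1)$ and $L(\operatorname{sgn}\boxtimes\mathbf 1)$ occur in the Kac module $M^-(\pi)$ with graded multiplicities $q^2$, $q$ and $q$. So this Kac module of atypicality one has a non-zero Jantzen layer in degree two, which never happens for finite-dimensional Kac modules of atypicality one.
\end{example}

\end{document}
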